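\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[textwidth=160mm,textheight=238mm,centering]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Om}{\Omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\MI}{\mathbf I}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\Ent}{\operatorname{Ent}}
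\newcommand{\hRW}{h_{\mathrm{RW}}}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathop{}\!\mathrm d}

\title[Furstenberg entropy and Gaussian environments]{Realization of Furstenberg entropy by Gaussian environments: Lie groups and discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For admissible random walks with finite first moment on a connected semisimple Lie group with finite center, we determine the set of Furstenberg entropies of ergodic stationary actions, provided that no factor is of type $\mathrm{Sp}(p,q)$ with $p>q\ge1$ or $F_{4(-20)}$. Without this proviso, we show that zero is isolated in this set exactly when the group has property~(T). We also prove that all possible values occur for cubulated groups and for lattices in products of real and complex hyperbolic isometry groups. These results follow from a continuity theorem for the entropy of a boundary point observed in a Gaussian environment.
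\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

In \cite{NZ00}, Nevo and Zimmer investigated which values the Furstenberg entropy takes on the ergodic stationary actions of a semisimple Lie group. They showed that, under a mixing hypothesis, a simple group of higher rank admits only finitely many values, whereas $\mathrm{PSL}_2(\R)$ admits infinitely many. They left open the description of the set of all values, and even whether it contains an interval \cite[p.~323]{NZ00}.

This is now known as the \emph{Furstenberg entropy realization problem}. Bowen solved it for simple random walk on free groups \cite{Bow14}. Brieussel and Zheng solved it for $\mathrm{SL}_d(\R)$, with step distributions of compact support and bounded density, and asked about the other simple Lie groups \cite[Theorem~1.8, Remark~1.9]{BZ23}. We answer their question for all simple Lie groups apart from one infinite family and one exceptional group.

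Let us fix the terminology. A probability measure $\mu$ on a locally compact group $G$ is \emph{admissible} if its support generates $G$ as a semigroup and some convolution power is absolutely continuous. A probability measure $\nu$ on a $G$-space $B$ is \emph{stationary} if $\mu*\nu=\nu$. Its \emph{Furstenberg entropy} is the averaged Kullback--Leibler divergence
\[
  h_\mu(B,\nu)=\int_G\KL(g\nu\,\|\,\nu)\dd\mu(g).
\]
We write $\Ent(G,\mu)$ for the set of entropies of all ergodic stationary spaces.

Suppose that $G$ is a connected semisimple Lie group with finite center. Let $\Delta$ be its set of simple restricted roots. For $I\subset\Delta$, let $P_I$ be the corresponding standard parabolic subgroup, so that $P_\varnothing$ is minimal and $P_\Delta=G$. Let $h_I$ be the entropy of the unique stationary measure on $G/P_I$. A root is \emph{isolated in $I$} if it belongs to $I$ and is orthogonal to the other roots in $I$. We denote by $I^\circ$ the set obtained from $I$ by deleting its isolated roots. Moments of $\mu$ refer to the distance in the symmetric space.

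\begin{theorem}\label{thm:main}
Let $G$ be a connected semisimple Lie group with finite center whose Lie algebra has no ideal isomorphic to $\mathfrak{sp}(p,q)$ with $p>q\ge1$ or to $\mathfrak f_{4(-20)}$. For every admissible probability measure $\mu$ with finite first moment,
\begin{equation}\label{eq:spectrum}
  \Ent(G,\mu)=\bigcup_{I\subset\Delta}[h_I,h_{I^\circ}].
\end{equation}
\end{theorem}

The inclusion of the left side in the right side is due to Brieussel and Zheng (see Theorem~\ref{thm:BZ}). Our contribution is the construction of actions with all these entropies. For $\mathrm{SO}_0(n,1)$, for $\mathrm{SU}(n,1)$, and for products of such groups, the theorem says that $\Ent(G,\mu)$ is the whole interval $[0,h_\varnothing]$.

Some restriction on $G$ is needed. Nevo proved that $0$ is an isolated point of $\Ent(G,\mu)$ whenever $G$ has property~(T) \cite{Nev03}. Hence \eqref{eq:spectrum} fails for $\mathrm{Sp}(n,1)$ with $n\ge2$ and for $F_{4(-20)}$. We do not determine $\Ent(G,\mu)$ for the excluded groups. However, our construction applies to every real or complex hyperbolic factor of a Levi subgroup (Theorem~\ref{thm:lie}), and this yields a converse to Nevo's theorem.

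\begin{corollary}\label{cor:gap}
Let $G$ be any connected semisimple Lie group with finite center, and let $\mu$ be admissible with finite first moment. Then $0$ is isolated in $\Ent(G,\mu)$ if and only if $G$ has property~\textup{(T)}.
\end{corollary}

The construction also works for discrete groups. In that setting, $\Ent(\Gamma,\mu)$ is contained in $[0,\hRW(\mu)]$, where $\hRW(\mu)=\lim_nH(\mu^{*n})/n$ is the asymptotic entropy \cite{KV83}. We identify a CAT(0) cube complex with its vertex set, equipped with the graph metric.

\begin{theorem}\label{thm:discrete}
Let a finitely generated group $\Gamma$ act isometrically on pointed spaces $(S_1,o_1),\ldots,(S_q,o_q)$, each of which is a real hyperbolic space, a complex hyperbolic space, or a CAT\textup{(0)} cube complex, of finite dimension. Put $|g|=\sum_id(o_i,go_i)$, and suppose that there is $C$ such that
\begin{equation}\label{eq:growth}
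  \#\{g\in\Gamma:|g|\le R\}\le Ce^{CR}\quad\text{for all }R\ge0.
\end{equation}
Then, for every admissible $\mu$ with $\sum_g|g|\mu(g)<\infty$,
\[
  \Ent(\Gamma,\mu)=[0,\hRW(\mu)].
\]
\end{theorem}

Condition \eqref{eq:growth} holds for proper cocompact actions on CAT(0) cube complexes. By a volume comparison, it also holds for discrete subgroups of finite products of the groups $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$, and $\mathrm{SL}_2$ over local fields. Thus the theorem covers all complex hyperbolic lattices, irreducible lattices such as $\mathrm{SL}_2(\mathbb Z[\sqrt2])$, and all finitely generated subgroups of $\mathrm{SL}_2(\overline{\mathbb Q})$. It also covers the simple groups of Burger and Mozes \cite{BM00}.

\subsection{Related work}
Bowen's actions are Poisson bundles over invariant random subgroups. His method was developed by Hartman and Tamuz \cite{HT15}, Hartman and Yadin \cite{HY18}, and Ron-George and Yadin \cite{RGY21}, with results for free, virtually free, and lamplighter groups. Brieussel and Zheng \cite{BZ23} treat free groups under the assumptions of finite entropy and finite logarithmic moment, which are weaker than ours in that case. They reach $\mathrm{SL}_d(\R)$ by inducing from a free lattice in $\mathrm{SL}_2(\R)$. See also \cite{BO26} for continuity on Bowen's bundles and \cite{Dod22} for entropy values of hyperbolic groups. For nonsingular actions of countable groups, which need not be stationary, Bowen, Hartman, and Tamuz showed that an entropy gap characterizes property~(T) \cite{BHT16}. Our construction uses neither lattices nor random subgroups.

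Our method is adapted from Sakamoto's proof that drift and entropy are continuous in the parameter of Bernoulli percolation on a hyperbolic group \cite{Sak26}. He views a measurable family of boundary measures as a joint law with a fixed marginal, and shows that stationarity survives weak limits. He then passes to the limit in a Furstenberg-type formula and in a Kaimanovich--Vershik formula, the latter through lower semicontinuity of Kullback--Leibler divergence. Sakamoto credits this last step to Silva \cite{Sil26}, and lower semicontinuity of the divergence is also used in \cite{BZ23}.

Several other ingredients have precedents. The shifted Gaussian measures of Lemma~\ref{lem:cameron-martin} are those of the nonsingular Gaussian actions of Arano, Isono, and Marrakchi \cite{AIM21}. Shifting a Gaussian field by an independent random vector is the basis of Shamov's approach to multiplicative chaos \cite{Sha16}. On a tree, our model is a version of the hidden path problem studied in \cite{ACHZ08}. Revealing a signal gradually through Gaussian noise is the principle of Eldan's stochastic localization \cite{Eld13}. Stationary measures on horofunctions were obtained from Ces\`aro averages by Karlsson and Ledrappier \cite{KL06}.

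\subsection{Questions}

\begin{question}
For $\mathrm{Sp}(n,1)$ with $n\ge2$ and for $F_{4(-20)}$, is $\Ent(G,\mu)\setminus\{0\}$ an interval?
\end{question}

The groups in Theorem~\ref{thm:discrete} act properly on Hilbert spaces, but our proof uses more than this.

\begin{question}
Does $\Ent(\Gamma,\mu)=[0,\hRW(\mu)]$ hold for every group with the Haagerup property and every finitely supported admissible measure?
\end{question}

\subsection{Outline of the proof}
The construction is easiest to describe on a tree. The walk converges to an end, with Busemann function $\beta$. Let $W$ be a random function on the vertices whose increments along the edges are independent standard Gaussians. We regard $W$ as an environment and observe only the function
\[
  t\beta+\sqrt t\,W
\]
modulo additive constants. Its law is stationary. It carries no information on the walk at $t=0$, and it reveals $\beta$ as $t\to\infty$. It therefore suffices to prove that this law is ergodic and that its entropy is continuous in $t$.

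Continuity is not evident, because two distinct ends give mutually singular conditional laws for every $t>0$. We first replace $\beta$ by the distance function from the position of the walk at time $n$. For this signal, raising the parameter by $s$ adds $O(sn)$ to the information about the first $n$ steps. A rerooting identity (Lemma~\ref{lem:rerooting}) converts this into a bound of $O(s)$ for the information about the first step, on average over $n$. The averages converge to a stationary family (Proposition~\ref{prop:existence}), and lower semicontinuity of the divergence carries the bound to the limit (Proposition~\ref{prop:increment}). The outcome is that the entropy is Lipschitz in $t$ (Theorem~\ref{thm:continuity}). Ergodicity follows from decay of covariances along the walk (Proposition~\ref{prop:ergodic}).

The only property of the tree used here is that its distance is a kernel of negative type. On real and complex hyperbolic spaces, $\log\cosh d$ is such a kernel. A simple group of higher rank has no unbounded invariant kernel of negative type, so we let the kernel depend on the limit point of the walk in $G/P_I$. The entropy then starts from $h_I$ instead of $0$. Sections~\ref{sec:lie} and~\ref{sec:discrete} identify its limit as $t\to\infty$ in the two settings.

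\section{Preliminaries}\label{sec:preliminaries}

\subsection{Mutual information}
All random variables take values in Polish spaces. We write $P_U$ for the law of $U$ and $P_{V|U}$ for a conditional law. The mutual information is
\[
  \MI(U;V)=\KL(P_{(U,V)}\,\|\,P_U\otimes P_V)=\E\,\KL(P_{V|U}\,\|\,P_V)\in[0,\infty].
\]
We use the data processing inequality and the chain rule $\MI(U;V,Y)=\MI(U;Y)+\MI(U;V\mid Y)$. For every measurable family of probability measures $Q_y$, the chain rule for the divergence gives
\begin{equation}\label{eq:reference}
  \MI(U;V\mid Y)\le\E\,\KL(P_{V|U,Y}\,\|\,Q_Y).
\end{equation}
The divergence is jointly lower semicontinuous for weak convergence \cite[Lemma~1.4.3]{DE97}. Hence, if $(U_n,V_n)\to(U,V)$ in law, then
\begin{equation}\label{eq:lsc}
  \MI(U;V)\le\liminf_{n\to\infty}\MI(U_n;V_n).
\end{equation}

\subsection{Random walks and boundary kernels}
Until the end of Section~\ref{sec:continuity}, $G$ is a countable group or a connected Lie group, with identity $e$. We fix a symmetric subadditive function $L:G\to[0,\infty)$ with $L(e)=0$, assumed locally Lipschitz in the Lie case. We also fix a probability measure $\mu$ on $G$, not necessarily admissible, such that
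\[
  \bar L=\int_GL\dd\mu<\infty.
\]
Let $\Om=G^{\mathbb N}$ carry the measure $\PP=\mu^{\mathbb N}$ and the shift $T$. For $\omega=(g_1,g_2,\ldots)$, we put $X_0=e$ and $X_n=g_1\cdots g_n$.

We call a stationary space $(B,\nu)$ \emph{$\mu$-ergodic} if every Borel set $A$ such that $\1_A(gy)=\1_A(y)$ for $\mu\otimes\nu$-almost every $(g,y)$ is null or conull. This implies ergodicity under every subgroup that carries $\mu$.

A kernel $\psi$ is of \emph{negative type} if $\psi(x,y)=\|b(x)-b(y)\|^2$ for some map $b$ into a real Hilbert space.

\begin{definition}[Boundary kernel]\label{def:kernel}
A \emph{boundary kernel} consists of a compact metrizable $G$-space $Z$, a Borel map $z:\Om\to Z$ with $z(\omega)=g_1z(T\omega)$ almost surely, and a continuous function $(u,x,y)\mapsto\psi_u(x,y)$ on $Z\times G\times G$ such that, for all $u\in Z$ and $g,w,x,y\in G$,
\begin{enumerate}[label=(\roman*)]
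\item $\psi_u$ is of negative type;
\item $\psi_{gu}(gx,gy)=\psi_u(x,y)$;
\item $|\psi_u(w,x)-\psi_u(w,y)|\le L(x^{-1}y)$.
\end{enumerate}
\end{definition}

We fix a boundary kernel. Taking $w=y$ in (iii) shows that $\psi_u(x,y)\le L(x^{-1}y)$.

Let $\cC$ be the space of continuous functions $f:G\to\R$ with $f(e)=0$, with the topology of locally uniform convergence. It is Polish, and $G$ acts on it continuously and linearly by
\[
  (gf)(x)=f(g^{-1}x)-f(g^{-1}).
\]
The subset
\[
  \cL=\{f\in\cC:|f(x)-f(y)|\le L(x^{-1}y)\text{ for all }x,y\in G\}
\]
is convex, invariant, and compact. On $\cL$, pointwise convergence on a dense subset of $G$ implies convergence. For $u\in Z$ and $w\in G$, we define $\xi_{u,w}\in\cL$ by
\[
  \xi_{u,w}(x)=\psi_u(w,x)-\psi_u(w,e).
\]
By (ii), we have $g\xi_{u,w}=\xi_{gu,gw}$.

\subsection{Gaussian environments}
By (i), the kernel
\begin{equation}\label{eq:covariance}
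  c_u(w,x)=\tfrac12\bigl(\psi_u(e,w)+\psi_u(e,x)-\psi_u(w,x)\bigr)
  =\tfrac12\bigl(\xi_{u,e}(x)-\xi_{u,w}(x)\bigr)
\end{equation}
is positive semidefinite. The centered Gaussian field $W$ on $G$ with covariance $c_u$ satisfies $W(e)=0$ and
\[
  \E\bigl(W(x)-W(y)\bigr)^2=\psi_u(x,y)\le L(x^{-1}y).
\]
Kolmogorov's criterion provides a continuous version, and we denote its law on $\cC$ by $\gamma_u$. The map $u\mapsto\gamma_u$ is Borel, because the finite-dimensional distributions are continuous in $u$. By (ii), we have $g\gamma_u=\gamma_{gu}$.

For $s>0$, let $\gamma^s_{u,w}$ be the law of $s\xi_{u,w}+\sqrt s\,W$, where $W$ has law $\gamma_u$. Then $g\gamma^s_{u,w}=\gamma^s_{gu,gw}$.

\begin{lemma}\label{lem:cameron-martin}
For all $u\in Z$, $w\in G$, and $s>0$,
\[
  \KL(\gamma^s_{u,w}\,\|\,\gamma^s_{u,e})=2s\,\psi_u(e,w)\le2sL(w).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:covariance}, the bijection $f\mapsto(f-s\xi_{u,e})/\sqrt s$ sends the two measures to the laws of $W+a\,c_u(w,\cdot)$ and $W$, where $a=-2\sqrt s$. By the Cameron--Martin formula, the first law has density $f\mapsto\exp\bigl(af(w)-a^2c_u(w,w)/2\bigr)$ with respect to the second. The divergence is therefore $a^2c_u(w,w)/2=2s\,\psi_u(e,w)$.
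\end{proof}

\subsection{Real and complex hyperbolic spaces}
We realize a real or complex hyperbolic space $\HH$ as the unit ball of $\R^n$ or $\mathbb C^n$, with the distance normalized by
\[
  \cosh d(x,y)=\frac{|1-\langle x,y\rangle|}{\sqrt{(1-|x|^2)(1-|y|^2)}}.
\]
The first assertion below goes back to Faraut and Harzallah \cite{FH74}.

\begin{lemma}\label{lem:hyperbolic}
The kernel $\varphi=\log\cosh d$ on $\HH$ is of negative type and satisfies
\[
  d-\log2\le\varphi\le d,\qquad|\varphi(w,x)-\varphi(w,y)|\le d(x,y).
\]
If $w_n\to\zeta\in\partial\HH$, then $\varphi(w_n,x)-\varphi(w_n,y)\to B_\zeta(x)-B_\zeta(y)$, where $B_\zeta$ is a Busemann function at $\zeta$.
\end{lemma}

\begin{proof}
The kernel
\[
  \kappa(x,y)=-\frac12\log|1-\langle x,y\rangle|=\sum_{j\ge1}\frac{\operatorname{Re}\langle x^{\otimes j},y^{\otimes j}\rangle}{2j}
\]
is positive semidefinite, and $\varphi(x,y)=\kappa(x,x)+\kappa(y,y)-2\kappa(x,y)$. The remaining assertions hold because $\log\cosh$ is $1$-Lipschitz and $r-\log\cosh r$ increases from $0$ to $\log2$ on $[0,\infty)$.
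\end{proof}

\section{Stationary boundary families}\label{sec:stationary}

\subsection{Stationary families and their entropy}
Our families are indexed by the path of the walk. Random variables are defined on extensions of $(\Om,\PP)$.

\begin{definition}[Stationary family]
Let $B$ be a Polish $G$-space. A measurable family $(\eta_\omega)_{\omega\in\Om}$ of probability measures on $B$ is \emph{stationary} if
\[
  \eta_\omega=g_1\eta_{T\omega}\quad\text{for $\PP$-almost every }\omega.
\]
A random variable $Y\in B$ is a \emph{stationary variable} if its conditional laws given $\omega$ form a stationary family.
\end{definition}

For example, $z$ is a stationary variable. So is any variable $W$ with conditional law $\gamma_{z(\omega)}$, and we call such a variable an \emph{environment}. The image of a stationary variable under an equivariant Borel map is stationary. A tuple of stationary variables that are conditionally independent given $\omega$ is stationary for the diagonal action.

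Let $Y$ be a stationary variable with law $\nu$. Its conditional law given $g_1$ is $g_1\nu$. Hence $\nu$ is a stationary measure and
\[
  h_\mu(B,\nu)=\MI(g_1;Y).
\]
We denote this number by $h(Y)$. The next lemma extends the additivity of boundary information in time (see \cite{KV83} and \cite[Section~5]{Sak26}) to variables that depend on the time.

\begin{lemma}\label{lem:rerooting}
Let $V_0,V_1,\ldots$ be random variables in a Polish $G$-space, with conditional laws $\kappa^n_\omega$ given $\omega$. Suppose that $\kappa^n_\omega=g_1\kappa^{n-1}_{T\omega}$ almost surely for every $n\ge1$. Then
\[
  \MI(g_1,\ldots,g_N;V_N)=\sum_{n=1}^N\MI(g_1;V_n).
\]
In particular, every stationary variable satisfies the Kaimanovich--Vershik identity
\begin{equation}\label{eq:kv}
  \MI(g_1,\ldots,g_N;Y)=Nh(Y).
\end{equation}
\end{lemma}

\begin{proof}
The conditional law of $g_1^{-1}V_N$ given $\omega$ is $\kappa^{N-1}_{T\omega}$. Thus $(g_2,\ldots,g_N,g_1^{-1}V_N)$ is independent of $g_1$ and has the law of $(g_1,\ldots,g_{N-1},V_{N-1})$. By the chain rule,
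\begin{align*}
  \MI(g_1,\ldots,g_N;V_N)&=\MI(g_1;V_N)+\MI(g_2,\ldots,g_N;g_1^{-1}V_N\mid g_1)\\
  &=\MI(g_1;V_N)+\MI(g_1,\ldots,g_{N-1};V_{N-1}).
\end{align*}
Induction on $N$ finishes the proof.
\end{proof}

\subsection{A stationary family of horofunctions}
We put $\xi_n(\omega)=\xi_{z(\omega),X_n}\in\cL$, so that
\begin{equation}\label{eq:xi-shift}
  \xi_{n+1}(\omega)=g_1\xi_n(T\omega)
\end{equation}
almost surely. This sequence need not converge, and we use its Ces\`aro averages. Let $U_N$ be uniform on $\{1,\ldots,N\}$ and independent of all other variables.

\begin{proposition}\label{prop:existence}
There exist a stationary family $(\eta_\omega)$ on $\cL$ and a sequence $N_j\to\infty$ with the following property. Let $V$ be any random variable. Given $\omega$, let $\xi$ have law $\eta_\omega$ and be independent of $V$. Then
\[
  (\omega,V,\xi_{U_{N_j}})\to(\omega,V,\xi)\quad\text{in law}.
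\]
\end{proposition}

\begin{proof}
Let $\lambda_N$ be the law of $(\omega,\xi_{U_N})$. These measures have first marginal $\PP$ and $\cL$ is compact, so they form a tight sequence. Choose a weak limit $\lambda=\lim_j\lambda_{N_j}$ and disintegrate it as $\PP(\dd\omega)\eta_\omega(\dd f)$.

Consider the continuous map
\[
  \Theta:G\times\Om\times\cL\to\Om\times\cL,\qquad\Theta(g,\omega,f)=\bigl((g,\omega),gf\bigr).
\]
By \eqref{eq:xi-shift}, it sends $\mu\otimes P_{(\omega,\xi_n)}$ to $P_{(\omega,\xi_{n+1})}$. Hence $\Theta_*(\mu\otimes\lambda_N)-\lambda_N$ has total variation at most $2/N$. In the limit, $\Theta_*(\mu\otimes\lambda)=\lambda$. Comparing disintegrations gives $\eta_\omega=g_1\eta_{T\omega}$.

Let $F_1$ and $F_2$ be bounded continuous functions, and put $a(\omega)=\E[F_1(\omega,V)\mid\omega]$. Then
\[
  \E\bigl[F_1(\omega,V)F_2(\xi_{U_N})\bigr]=\int a(\omega)F_2(f)\dd\lambda_N(\omega,f).
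\]
Replacing $a$ by a bounded continuous function $a'$ changes this integral by at most $\|F_2\|_\infty\|a-a'\|_{L^1(\PP)}$, uniformly in $N$, and likewise for $\lambda$. So the integrals converge along $N_j$ to $\int aF_2\dd\lambda=\E[F_1(\omega,V)F_2(\xi)]$. The laws of the triples are tight, and such products determine their limit points.
\end{proof}

We fix such a family and let $\beta(\omega)\in\cL$ be its barycenter:
\[
  \beta(\omega)(x)=\int_\cL f(x)\dd\eta_\omega(f).
\]
Since the action is linear, $\beta(\omega)=g_1\beta(T\omega)$. If $\xi_n$ converges almost surely, then $\eta_\omega$ is the point mass at the limit and $\beta=\lim_n\xi_n$.

\section{Continuity of the entropy}\label{sec:continuity}

Let $W$ be an environment. We study the stationary variables in $Z\times\cC$ defined by
\[
  Y_t=\bigl(z,\,t\beta+\sqrt t\,W\bigr)\quad(0\le t<\infty),\qquad Y_\infty=(z,\beta).
\]

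\subsection{The cost of one observation}

\begin{proposition}\label{prop:increment}
Let $Y$ be a stationary variable such that $z$ is almost surely a measurable function of $Y$. Let $W'$ be an environment, and let $\xi$ have conditional law $\eta_\omega$. Suppose that $Y$, $W'$, and $\xi$ are conditionally independent given $\omega$. Then, for every $s>0$,
\begin{align}
  h\bigl(Y,\,s\xi+\sqrt s\,W'\bigr)&\le h(Y)+2s\bar L,\label{eq:increment-xi}\\
  h\bigl(Y,\,s\beta+\sqrt s\,W'\bigr)&\le h(Y)+2s\bar L.\label{eq:increment-beta}
\end{align}
\end{proposition}

\begin{proof}
Put $\phi_n=s\xi_n+\sqrt s\,W'$. The conditional law of $\phi_n$ given $(\omega,Y)$ is $\gamma^s_{z,X_n}$. Since $Y$ determines $z$, this is also its conditional law given $(g_1,\ldots,g_n,Y)$. We apply \eqref{eq:reference} with the reference measure $\gamma^s_{z,e}$, which is a function of $Y$. Lemma~\ref{lem:cameron-martin} gives
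\[
  \MI(g_1,\ldots,g_N;\phi_N\mid Y)\le2s\,\E L(X_N)\le2sN\bar L.
\]
The variables $V_n=(Y,\phi_n)$ satisfy the hypothesis of Lemma~\ref{lem:rerooting}, because $Y$ is stationary and
\[
  \gamma^s_{z(\omega),X_n(\omega)}=g_1\gamma^s_{z(T\omega),X_{n-1}(T\omega)}.
\]
That lemma, the chain rule, and \eqref{eq:kv} now yield
\[
  \sum_{n=1}^N\MI(g_1;Y,\phi_n)=\MI(g_1,\ldots,g_N;Y,\phi_N)\le Nh(Y)+2sN\bar L.
\]
As $U_N$ is independent of everything else,
\[
  \MI(g_1;Y,\phi_{U_N})\le\MI(g_1;Y,\phi_{U_N},U_N)=\frac1N\sum_{n=1}^N\MI(g_1;Y,\phi_n)\le h(Y)+2s\bar L.
\]
By Proposition~\ref{prop:existence} with $V=(Y,W')$, the triple $(g_1,Y,\phi_{U_{N_j}})$ converges in law to $(g_1,Y,s\xi+\sqrt s\,W')$. Thus \eqref{eq:increment-xi} follows from \eqref{eq:lsc}.

To pass to the barycenter, take copies $\xi^{(1)},\xi^{(2)},\ldots$ of $\xi$ and environments $W^{(1)},W^{(2)},\ldots$ such that all these variables, $Y$, and $W'$ are conditionally independent given $\omega$. Fix $k\ge1$ and put
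\[
  \phi^{(i)}=\frac sk\,\xi^{(i)}+\sqrt{\frac sk}\,W^{(i)}.
\]
Each tuple $(Y,\phi^{(1)},\ldots,\phi^{(i)})$ is stationary and determines $z$. Applying \eqref{eq:increment-xi} $k$ times with parameter $s/k$, we get
\[
  \MI\Bigl(g_1;Y,\sum_{i=1}^k\phi^{(i)}\Bigr)\le h\bigl(Y,\phi^{(1)},\ldots,\phi^{(k)}\bigr)\le h(Y)+2s\bar L.
\]
Jointly with $(\omega,Y)$, the sum has the same law as
\[
  \frac sk\sum_{i=1}^k\xi^{(i)}+\sqrt s\,W'.
\]
By the law of large numbers, applied conditionally on $\omega$ at a countable dense set of points of $G$, this converges almost surely to $s\beta+\sqrt s\,W'$. A second use of \eqref{eq:lsc} proves \eqref{eq:increment-beta}.
\end{proof}

\subsection{Dependence on the parameter}

\begin{theorem}\label{thm:continuity}
For all $t\ge0$ and $s>0$,
\[
  h(Y_t)\le h(Y_{t+s})\le h(Y_t)+2s\bar L.
\]
Moreover, $h(Y_0)=h(z)$ and $\lim_{t\to\infty}h(Y_t)=h(z,\beta)$.
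\end{theorem}

\begin{proof}
Let $W'$ be an environment that is conditionally independent of $W$ given $\omega$. Conditionally on $\omega$, the sum of $t\beta+\sqrt t\,W$ and $s\beta+\sqrt s\,W'$ has the law of $(t+s)\beta+\sqrt{t+s}\,W$. The upper bound therefore follows from data processing and \eqref{eq:increment-beta} with $Y=Y_t$.

Next put $r=t+s$. Conditionally on $\omega$, the function
\[
  \frac tr\bigl(r\beta+\sqrt r\,W\bigr)+\sqrt{t-\frac{t^2}{r}}\;W'
\]
has the law of $t\beta+\sqrt t\,W$. The conditional law of $W'$ given $(\omega,W)$ depends only on $z$, which is a coordinate of $Y_r$. Data processing gives $h(Y_t)\le h(Y_r)$. For the same reason, $h(Y_t)\le h(z,\beta)$.

The value at $t=0$ is clear. For $t>0$, we have $h(Y_t)=\MI(g_1;z,\beta+W/\sqrt t)$, and $\beta+W/\sqrt t\to\beta$ almost surely. Hence \eqref{eq:lsc} gives $\lim_th(Y_t)\ge h(z,\beta)$.
\end{proof}

\subsection{Ergodicity}
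We say that the boundary kernel is \emph{weakly mixing} if, for all $x,y\in G$,
\begin{equation}\label{eq:mixing}
  \lim_{N\to\infty}\frac1N\sum_{n=1}^N\E\bigl|\xi_{z,X_ny}(x)-\xi_{z,X_n}(x)\bigr|=0.
\end{equation}

\begin{proposition}\label{prop:ergodic}
If the boundary kernel is weakly mixing, then the law of $Y_t$ is $\mu$-ergodic for every $t\in[0,\infty]$.
\end{proposition}

\begin{proof}
The map $\widehat T(\omega,W)=(T\omega,g_1^{-1}W)$ preserves the law of $(\omega,W)$, and $\widehat T(\omega,W)$ is independent of $g_1$. We first show that $\widehat T$ is ergodic. The functions
\[
  F(\omega,W)=a(\omega)\exp\Bigl(i\sum_jr_jW(x_j)\Bigr),
\]
with $a$ bounded and measurable and with finitely many $r_j\in\R$ and $x_j\in G$, span a dense subspace of $L^2$. Let $F'$ be another such function, with data $a',r_l',y_l$. Write $\bar F$ and $\bar F'$ for the conditional expectations given $\omega$. Since $W$ is conditionally Gaussian,
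\[
  \E\bigl[F\cdot F'\circ\widehat T^n\bigm|\omega\bigr]=\bar F(\omega)\,\bar F'(T^n\omega)\,e^{-C_n(\omega)},
\]
where, by \eqref{eq:covariance},
\[
  C_n=\sum_{j,l}r_jr_l'\bigl(c_z(X_ny_l,x_j)-c_z(X_n,x_j)\bigr)
  =\frac12\sum_{j,l}r_jr_l'\bigl(\xi_{z,X_n}(x_j)-\xi_{z,X_ny_l}(x_j)\bigr).
\]
The variables $C_n$ are uniformly bounded, because $|\xi_{u,w}(x)|\le L(x)$. By \eqref{eq:mixing}, the Ces\`aro averages of $\E|e^{-C_n}-1|$ tend to zero. Since $T$ is ergodic, the Ces\`aro averages of $\E[F\cdot F'\circ\widehat T^n]$ tend to $\E F\,\E F'$. Thus $\widehat T$ is ergodic.

Now let $A$ be a set as in the definition of $\mu$-ergodicity. We have $Y_t=g_1(Y_t\circ\widehat T)$, where $Y_t\circ\widehat T$ is independent of $g_1$ and has the law of $Y_t$. Hence $\1_A(Y_t)$ is almost surely $\widehat T$-invariant, and so it is constant.
\end{proof}

The intermediate value theorem now gives the statement used in the applications.

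\begin{corollary}\label{cor:interval}
For a weakly mixing boundary kernel, every real number in $[h(z),h(z,\beta)]$ is the entropy of a $\mu$-ergodic stationary measure on $Z\times\cC$.
\end{corollary}

\section{Realization for semisimple Lie groups}\label{sec:lie}

In this section, $G$ is a connected semisimple Lie group with finite center. Let $K$ be a maximal compact subgroup, let $S=G/K$ have base point $o$, and let $\mathfrak a$ be the Cartan subspace on which the restricted roots are defined. We write $P=P_\varnothing$.

\subsection{Projections to rank one}
We recall the geometry of a parabolic subgroup; see \cite[Section~I.1]{BJ06}. Let $P_I=M_IA_IN_I$ be the Langlands decomposition. The group $P_I$ acts transitively on $S$. It acts isometrically on the symmetric space $S_I=M_I/(K\cap M_I)$, with $A_IN_I$ acting trivially. The horospherical decomposition $S\cong N_I\times A_I\times S_I$ gives a smooth $P_I$-equivariant surjection $S\to S_I$.

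The irreducible factors of $S_I$ correspond to the connected components of the Dynkin diagram of $I$, and $P_I$ preserves each of them. A root $\alpha$ isolated in $I$ corresponds to a factor $\HH_\alpha$ of rank one. This is a real, complex, quaternionic, or octonionic hyperbolic space according as the root space $\mathfrak g_{2\alpha}$ has dimension $0$, $1$, $3$, or $7$. Let
\[
  p_\alpha:S\to\HH_\alpha
\]
be the resulting projection. It is Lipschitz, being smooth and equivariant under a transitive group of isometries. If $H\in\mathfrak a$ and $\alpha(H)>0$, then $t\mapsto p_\alpha(\exp(tH)o)$ is a geodesic ray of positive speed. Its endpoint $\zeta_\alpha\in\partial\HH_\alpha$ does not depend on $H$, and the stabilizer of $\zeta_\alpha$ in $P_I$ is $P_{I\setminus\{\alpha\}}$.

We call $\mu$ \emph{Zariski dense} if its support generates a subgroup with Zariski dense image in the adjoint group. Admissible measures have this property. If $\mu$ is Zariski dense with finite first moment, then $G/P$ carries a unique stationary measure and the Lyapunov vector $H_\mu\in\mathfrak a$ lies in the open Weyl chamber. These are theorems of Guivarc'h--Raugi and Gol'dsheid--Margulis; see \cite[Chapter~10]{BQ16}. In particular, the numbers $h_I$ are defined. By Kaimanovich's multiplicative ergodic theorem \cite{Kai89}, there is a measurable map $k:\Om\to K$ such that almost surely
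\begin{equation}\label{eq:tracking}
  \frac1n\,d\bigl(X_no,\,k(\omega)\exp(nH_\mu)o\bigr)\to0.
\end{equation}
This property determines the flag $k(\omega)P$. Hence $k(\omega)P=g_1k(T\omega)P$, and the law of this flag is the stationary measure on $G/P$.

\subsection{Intervals of entropies}
The next theorem does not require admissibility, so it also applies to random walks on countable Zariski dense subgroups.

\begin{theorem}\label{thm:lie}
Let $\mu$ be Zariski dense with finite first moment. Let $I\subset\Delta$, and let $J$ be a set of roots isolated in $I$ such that $\dim\mathfrak g_{2\alpha}\le1$ for all $\alpha\in J$. Then every real number in $[h_I,h_{I\setminus J}]$ is the entropy of a $\mu$-ergodic stationary $G$-space.
\end{theorem}

\begin{proof}
We take $Z=G/P_I$ and $z(\omega)=k(\omega)P_I$, so that $h(z)=h_I$. For $u=gP_I$, we define
\[
  \psi_u(x,y)=\sum_{\alpha\in J}\varphi_\alpha\bigl(p_\alpha(g^{-1}xo),\,p_\alpha(g^{-1}yo)\bigr),
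\]
where $\varphi_\alpha$ is the kernel of Lemma~\ref{lem:hyperbolic} on $\HH_\alpha$. Since $P_I$ acts on $\HH_\alpha$ by isometries, the value does not depend on the representative $g$. The function is continuous and equivariant. By Lemma~\ref{lem:hyperbolic} and the Lipschitz property of the maps $p_\alpha$, it is a boundary kernel for $L(g)=C\,d(o,go)$ with $C$ large enough.

Let $u_0=eP_I$, and define $f_0\in\cC$ by
\[
  f_0(x)=\sum_{\alpha\in J}\bigl(B_{\zeta_\alpha}(p_\alpha(xo))-B_{\zeta_\alpha}(p_\alpha(o))\bigr).
\]
Fix $y\in G$ and a path satisfying \eqref{eq:tracking}, and write $k=k(\omega)$. The point $p_\alpha(k^{-1}X_nyo)$ is at sublinear distance from $p_\alpha(\exp(nH_\mu)o)$, which moves towards $\zeta_\alpha$ along a ray at positive speed. Hence $p_\alpha(k^{-1}X_nyo)\to\zeta_\alpha$. Lemma~\ref{lem:hyperbolic} gives
\[
  \xi_{z,X_ny}=k\,\xi_{u_0,\,k^{-1}X_ny}\to kf_0.
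\]
The limit does not depend on $y$, so \eqref{eq:mixing} holds by bounded convergence. Taking $y=e$, we also obtain
\[
  (z,\beta)=k(\omega)\cdot(u_0,f_0).
\]

The map $(p_\alpha)_{\alpha\in J}$ is onto $\prod_{\alpha\in J}\HH_\alpha$, and a Busemann function modulo constants determines its boundary point. Therefore an element of $P_I$ fixes $f_0$ exactly when it fixes every $\zeta_\alpha$ with $\alpha\in J$. The stabilizer of $(u_0,f_0)$ in $G$ is thus $P_{I\setminus J}$. The orbit map is a continuous equivariant injection $G/P_{I\setminus J}\to Z\times\cC$, and it sends the stationary measure to the law of $(z,\beta)$. Hence $h(z,\beta)=h_{I\setminus J}$, and Corollary~\ref{cor:interval} applies.
\end{proof}

For the opposite inclusion we use the following result.

\begin{theorem}[{Brieussel--Zheng \cite[Theorem~1.7]{BZ23}}]\label{thm:BZ}
Let $G$ be a connected semisimple Lie group with finite center. Let $\mu$ be an admissible measure whose Poisson boundary has finite Furstenberg entropy. Then
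\[
  \Ent(G,\mu)\subset\bigcup_{I\subset\Delta}[h_I,h_{I^\circ}].
\]
\end{theorem}

In \cite{BZ23}, the set $I^\circ$ is described as the largest subset of $I$ whose Levi subgroup has no noncompact simple factor of real rank one. This agrees with our definition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For admissible $\mu$, the Poisson boundary is $G/P$ \cite{Fur63a}. Furstenberg's formula \cite{Fur63b} gives its entropy as the sum of $\alpha(H_\mu)$ over the positive restricted roots, counted with multiplicity. This is finite, so Theorem~\ref{thm:BZ} gives one inclusion in \eqref{eq:spectrum}.

By the table of root multiplicities \cite[Chapter~X]{Hel78}, the only simple Lie algebras having a simple restricted root with $\dim\mathfrak g_{2\alpha}>1$ are $\mathfrak{sp}(p,q)$ with $p>q\ge1$ and $\mathfrak f_{4(-20)}$. Under our hypothesis, Theorem~\ref{thm:lie} therefore applies to every $I$ with $J=I\setminus I^\circ$. This gives the other inclusion.
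\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $G$ has property~(T), then $0$ is isolated by \cite{Nev03}. Otherwise, the Lie algebra of $G$ has a simple ideal $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$ \cite[Section~3.5]{BHV08}. Its simple root $\alpha$ is isolated in $\Delta$ and has $\dim\mathfrak g_{2\alpha}\le1$. Theorem~\ref{thm:lie} shows that $\Ent(G,\mu)$ contains $[0,h_{\Delta\setminus\{\alpha\}}]$. The right endpoint is positive, because a stationary measure of zero entropy is invariant and $\partial\HH_\alpha$ has no $G$-invariant probability measure.
\end{proof}

\section{Realization for discrete groups}\label{sec:discrete}

We now assume the hypotheses of Theorem~\ref{thm:discrete}, and take $G=\Gamma$ and $L(g)=|g|$. We take $Z$ to be a point and omit it from the notation. By \eqref{eq:growth} and the moment assumption, $\mu$ has finite Shannon entropy. The drift is $\ell=\lim_n\E|X_n|/n$.

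\subsection{The kernel}
We put $\psi=\sum_i\psi_i$, with the summands defined as follows. If $S_i$ is a hyperbolic space, then $\psi_i(x,y)=\log\cosh d(xo_i,yo_i)$ when $\Gamma o_i$ is unbounded, and $\psi_i=0$ when it is bounded. If $S_i$ is a cube complex, then $\psi_i(x,y)$ is the number of hyperplanes with infinite $\Gamma$-orbit that separate $xo_i$ from $yo_i$.

\begin{lemma}\label{lem:discrete-kernel}
The function $\psi$ is a weakly mixing boundary kernel. There is $C_0$ such that
\begin{equation}\label{eq:comparison}
  \bigl|\psi(x,y)-|x^{-1}y|\bigr|\le C_0\quad\text{for all }x,y\in\Gamma.
\end{equation}
\end{lemma}

\begin{proof}
We may treat each summand separately. In each case, we exhibit an orthogonal representation $\pi$ and a map $b$ such that
\[
  b(gy)=b(g)+\pi(g)b(y),\qquad\psi_i(x,y)=\|b(x)-b(y)\|^2,
\]
and such that $\pi\otimes\pi$ has no nonzero invariant vector. By \eqref{eq:covariance}, the contribution of $\psi_i$ to $\xi_g(x)-\xi_{gy}(x)$ is then $2\langle b(x),\pi(g)b(y)\rangle$. A hyperbolic factor with bounded orbit needs no discussion.

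Let $S_i$ be a hyperbolic space with unbounded orbit. Lemma~\ref{lem:hyperbolic} gives the Lipschitz bound and the comparison with the distance. Since $\psi_i$ is invariant and of negative type, there is a pair $(\pi,b)$ satisfying the two displayed identities for which $b(\Gamma)$ spans a dense subspace. Choose $w_m\in\Gamma$ such that $w_mo_i$ converges to a boundary point. For every $y$, the sequence $w_myo_i$ has the same limit. Lemma~\ref{lem:hyperbolic} gives $\langle b(x),\pi(w_m)b(y)\rangle\to0$. Thus $\pi(w_m)$, and hence $(\pi\otimes\pi)(w_m)$, tends weakly to zero. This excludes invariant vectors.

Let $S_i$ be a cube complex. Then $\psi_i$ is a pseudometric bounded by $d(xo_i,yo_i)$, which gives the Lipschitz bound. A hyperplane separating two points of $\Gamma o_i$ is a translate of one separating $o_i$ from $so_i$, for some $s$ in a fixed finite generating set. So only finitely many of these hyperplanes have finite orbit, which gives the comparison with the distance. Let $\mathfrak H$ be the set of half-spaces with infinite orbit, and let $\sigma(x)\subset\mathfrak H$ consist of those containing $xo_i$. We take the permutation representation on $\ell^2(\mathfrak H)$ and $b(x)=(\1_{\sigma(x)}-\1_{\sigma(e)})/\sqrt2$. All orbits in $\mathfrak H\times\mathfrak H$ are infinite, so $\pi\otimes\pi$ has no nonzero invariant vector.

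Finally, consider the contraction $\Pi=\sum_g\mu(g)(\pi\otimes\pi)(g)$. Its fixed vectors are $\Gamma$-invariant by strict convexity, so they vanish. The mean ergodic theorem gives
\[
  \frac1N\sum_{n=1}^N\E\langle b(x),\pi(X_n)b(y)\rangle^2
  =\frac1N\sum_{n=1}^N\bigl\langle b(x)\otimes b(x),\Pi^n(b(y)\otimes b(y))\bigr\rangle\to0.
\]
The Cauchy--Schwarz inequality now yields \eqref{eq:mixing}.
\end{proof}

\subsection{The entropy of the barycenter}
It remains to prove that $h(\beta)\ge\hRW(\mu)$. We argue as in Kaimanovich's ray criterion \cite{Kai00}, starting from a formula for the drift in the form used in \cite{KL06} and \cite[Section~4]{Sak26}.

\begin{lemma}[Furstenberg-type formula]\label{lem:furstenberg}
For every $n\ge1$, we have $\E[\beta(X_n)]=-n\ell$.
\end{lemma}

\begin{proof}
Put $a_m=\E\psi(e,X_m)$. By \eqref{eq:comparison}, $a_m/m\to\ell$. Invariance of $\psi$ gives $\E[\xi_m(g_1)]=a_{m-1}-a_m$, and therefore $\E[\xi_{U_N}(g_1)]=-a_N/N$. The function $(\omega,f)\mapsto f(g_1)$ is continuous on $\Om\times\cL$ and is dominated by the integrable function $|g_1|$. Proposition~\ref{prop:existence} thus gives $\E[\beta(g_1)]=-\ell$. Since $\beta(\omega)=X_j\beta(T^j\omega)$, we have
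\[
  \beta(\omega)(X_{j+1})-\beta(\omega)(X_j)=\beta(T^j\omega)(g_{j+1}).
\]
We take expectations and sum over $0\le j<n$.
\end{proof}

Let $\mathcal F\subset\cL$ be the closure of $\{\xi_w:w\in\Gamma\}$. Almost every $\eta_\omega$ is carried by $\mathcal F$.

\begin{lemma}\label{lem:counting}
There is $C_1$ such that, for every $f\in\mathcal F$ and all integers $R,r\ge0$,
\[
  \#\{g\in\Gamma:|g|\le R,\ |g|+f(g)\le r\}\le(R+1)^{C_1}e^{C_1(r+1)}.
\]
\end{lemma}

\begin{proof}
The set $\{g:|g|\le R\}$ is finite, so we can choose $w$ with $|\xi_w-f|\le1$ on it. Put $r'=r+1+2C_0$. By \eqref{eq:comparison}, every $g$ being counted satisfies $|g|+|g^{-1}w|-|w|\le r'$. The left side is a sum of nonnegative terms, one for each factor. Hence, for each $i$,
\[
  d(o_i,go_i)+d(go_i,wo_i)-d(o_i,wo_i)\le r'.
\]

In a hyperbolic factor, $go_i$ is therefore within $r'+O(1)$ of its projection to the geodesic $[o_i,wo_i]$. This projection is at distance at most $R$ from $o_i$. So $go_i$ lies in one of $R+1$ balls of radius $r'+O(1)$.

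In a cube complex of dimension $D$, the median $m$ of $o_i,go_i,wo_i$ satisfies $d(go_i,m)\le r'/2$ and $d(o_i,m)\le R$. We count the possible medians as in \cite{BCGNW09}. Consider the half-spaces that contain $wo_i$ but not $o_i$. Any two of them are nested or cross, and at most $D$ of them cross pairwise. By Dilworth's theorem, they can be partitioned into at most $D$ chains. The vertex $m$ is determined by the number of half-spaces in each chain that contain it. This leaves at most $(R+1)^D$ possibilities.

Consequently, $(go_i)_i$ lies in one of $(R+1)^{O(1)}$ balls of radius $O(r+1)$ in $\prod_iS_i$. If $g$ and $g'$ give points of the same ball, then $|g^{-1}g'|=O(r+1)$. The lemma follows from \eqref{eq:growth}.
\end{proof}

\begin{proposition}\label{prop:maximal}
We have $h(\beta)\ge\hRW(\mu)$.
\end{proposition}

\begin{proof}
Let $\xi$ have conditional law $\eta_\omega$. Since $\E[\xi\mid\omega]=\beta$, we also have $\E[\xi\mid\beta]=\beta$. We sample $f\in\mathcal F$ from the conditional law of $\xi$ given $\beta$, independently of $\omega$ given $\beta$. Then $\E[f(x)\mid\omega]=\beta(x)$ for all $x\in\Gamma$, and Lemma~\ref{lem:furstenberg} gives $\E[f(X_n)]=-n\ell$. The nonnegative integer variables
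\[
  R_n=\lceil|X_n|\rceil,\qquad r_n=\lceil|X_n|+f(X_n)\rceil
\]
therefore satisfy $\E R_n=O(n)$ and $\E r_n=o(n)$. In particular, their Shannon entropies are $O(\log n)$. By conditional independence and Lemma~\ref{lem:counting},
\begin{align*}
  H(X_n\mid\beta)=H(X_n\mid\beta,f)&\le H(R_n)+H(r_n)+H(X_n\mid f,R_n,r_n)\\
  &\le O(\log n)+C_1\E\log(R_n+1)+C_1(\E r_n+1)=o(n).
\end{align*}
By \eqref{eq:kv} and data processing,
\[
  nh(\beta)\ge\MI(X_n;\beta)=H(X_n)-o(n).
\]
We divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Here $h(z)=0$. Lemma~\ref{lem:discrete-kernel}, Corollary~\ref{cor:interval}, and Proposition~\ref{prop:maximal} show that $\Ent(\Gamma,\mu)$ contains $[0,\hRW(\mu)]$. The reverse inclusion is the inequality of Kaimanovich and Vershik recalled in the introduction.
\end{proof}

\end{document}
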